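\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\hD}{\widehat D}
\newcommand{\curl}{\operatorname{\mathbf{curl}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
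\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CV}{\mathcal{V}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\title{Wavenumber-explicit stability of Maxwell scattering and of the $hp$-BEM
for the electric field integral equation on non-trapping polyhedral surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider time-harmonic electro-magnetic scattering at a perfectly conducting
polyhedral surface, which may be open or closed. If the surface traps no ray of
geometrical optics, we prove the optimal high-frequency resolvent estimate known for
smooth non-trapping obstacles. The result covers all star-shaped Lipschitz polyhedra,
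plane polygonal screens and corner reflectors, although each of them traps diffracted
rays. As a consequence, the inf-sup constant of the electric field integral equation
and the threshold for quasi-optimality of its $hp$-boundary element discretisation are
bounded explicitly in the wave number. The main ingredient is a propagation theorem for
defect measures at edges and vertices, which includes waves that glide along faces and
edges.

\bigskip\noindent
{\em Key words}: Maxwell's equations, electric field integral equation, non-trapping
polyhedra, resolvent estimate, diffraction, $hp$-boundary element method

\noindent
{\em AMS Subject Classification}: 35P25, 35Q61, 65N38, 65N12, 78A45
\end{abstract}

\section{Introduction and formulation of the problem}\label{sec_intro}

In this paper we determine how the stability of electro-magnetic scattering at a
non-trapping polyhedral conductor depends on the wave number $k$. We then use the answer
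to make the convergence theory of the $hp$-version of the boundary element method (BEM)
for the electric field integral equation (EFIE) explicit in $k$.

For fixed $k$, the Galerkin BEM for the EFIE on polyhedral surfaces is well understood.
Quasi-optimal convergence was proved for the $h$-version in \cite{HS,BC}, and for the
$hp$-version with quasi-uniform meshes by Bespalov and Heuer \cite{BH}. Shape-regular
meshes with variable degrees and anisotropic graded meshes were treated in \cite{BHH}
and \cite{BN}. These proofs rest on compactness. They do not say how the error constant,
or the number of unknowns from which on the estimate holds, depends on $k$.
Wavenumber-explicit theories of boundary and finite elements, such as \cite{LM,GRS,CGS},
need a bound for the solution operator of the continuous problem as an input. For
polyhedral conductors this bound has been missing.

For a smooth obstacle the picture is classical. If no ray is trapped, the cut-off
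resolvent is $O(k^{-1})$ in $L^2$; see \cite{Vai,MRS,MS}, and \cite{Yam} for the
propagation of singularities for Maxwell's equations. For non-smooth obstacles,
multiplier identities give this bound in the star-shaped sound-soft case \cite{CM}.
Integral equations are estimated for plane acoustic screens in \cite{CH} and for general
sound-soft obstacles in \cite{CS}, and polynomial bounds outside a small set of wave
numbers are proved in \cite{LSW}. The multiplier method fails for a perfect conductor,
as it does for a sound-hard obstacle, because the boundary term contains the indefinite
factor $|\bE\cdot\bn|^2-|\bH\times\bn|^2$.

In two dimensions, Baskin and Wunsch \cite{BW} proved the optimal bound for non-trapping
polygons, building on the theory of conic diffraction \cite{CT,MW}. In three dimensions
there are propagation theorems on manifolds with corners \cite{Vasy,MVW}, but
singularities can follow diffracted rays, and every polyhedron traps such rays. They run
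across a face from edge to edge, or along an edge from vertex to vertex. These rays are
tangent to the boundary, and an edge ends in a vertex whose cross-section is itself
singular. To our knowledge, the optimal bound was not known even for a perfectly
conducting cube or square plate.

We prove it for every polyhedral surface that traps no geometric ray. As in Burq's
proof for smooth obstacles \cite{Burq}, we argue by contradiction and study a defect
measure. Two facts about cones guide the analysis: geometric rays correspond to paths of
length $\pi$ in the cross-section \cite{CT}, and only a wave that focuses on the tip is
strongly diffracted \cite{MW}. The new observation is that a trapped wave cannot focus.
At all but finitely many points of an edge it arrives from finitely many angles for each
tangential momentum, and this forces it to continue geometrically. Its energy is
therefore confined to a finite graph. We follow such energy through the vertices by an
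exact formula for the wave group on a spherical spindle.

Let $\G$ be a relatively open subset of the boundary of a bounded Lipschitz polyhedron
in $\R^3$. We assume that $\partial\G$ is empty or consists of finitely many disjoint
simple closed polygons. The surface need not be connected. We denote by $D$ the
unbounded component of $\R^3\setminus\bar\G$, by $B_R$ the ball of radius $R$ about the
origin, and set $D_R=D\cap B_R$. For $k>0$ and compactly supported $\bff\in\bL^2(D)$,
the scattering problem is: {\em find a radiating field $\bE$, locally in
$\bH(\curl)$ up to the boundary, such that}
\begin{equation}\label{bvp}
  \curl\curl\bE-k^2\bE=\bff\quad\hbox{in }D,\qquad
  \bE\times\bn=0\quad\hbox{on }\partial D .
\end{equation}
Here ``radiating'' refers to the Silver--M\"uller condition. By Rellich's lemma and the
Fredholm alternative, \eqref{bvp} is well posed, uniformly for $k$ in compact subsets of
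$(0,\infty)$; see \cite{Ned,BC}.

Let $\bX$ be the energy space of the EFIE, that is, $\bH^{-1/2}(\dv_\G,\G)$ on a closed
surface and $\tilde\bH^{-1/2}_0(\dv_\G,\G)$ on an open one \cite{BC,BH}. Let $\Psi_k$ be
the single layer operator with kernel $e^{ik|x-y|}/(4\pi|x-y|)$. Given $\bg\in\bX'$, the
EFIE is: {\em find $\bu\in\bX$ such that}
\begin{equation}\label{efie}
  a_k(\bu,\bv):=\langle\Psi_k\dv_\G\bu,\dv_\G\bv\rangle-k^2\langle\Psi_k\bu,\bv\rangle
  =\langle\bg,\bv\rangle\quad\forall\bv\in\bX .
\end{equation}
We equip $\bX$ with the $k$-weighted norm $\|\bv\|_k:=a_{ik}(\bv,\bv)^{1/2}$.

Section~\ref{sec_main} defines the discretisation and the non-trapping condition and
states the results. Section~\ref{sec_prelim} collects facts about rays, about waves on
the cross-sections of cones, and about the radial equation. In Section~\ref{sec_dec} we
construct the defect measure and decompose the field near a point.
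Section~\ref{sec_diff} contains the two propagation results. The theorems are proved in
Sections~\ref{sec_proof1} and~\ref{sec_proof2}, and Section~\ref{sec_concl} discusses
the acoustic case and open questions.

The letters $C,c$ stand for positive constants that do not depend on $k$, $h$, $p$ or
the functions being estimated.

\section{The $hp$-version of the BEM and the main results}\label{sec_main}

We consider a shape-regular family of conforming meshes of plane triangles on $\G$, with
maximal diameter $h$. Let $\bX_{hp}\subset\bX$ be the Raviart--Thomas space of order
$p\ge1$, where $p=1$ is the lowest order. The Galerkin method is: {\em find
$\bu_{hp}\in\bX_{hp}$ such that}
\begin{equation}\label{bem}
  a_k(\bu_{hp},\bv)=\langle\bg,\bv\rangle\quad\forall\bv\in\bX_{hp}.
\end{equation}

Rays are most easily described on the {\em double} $\hD$ of $D$. We complete $D$ in its
path metric, so that a screen has two sides, and glue two copies along the boundary. The
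space $\hD$ is a flat manifold away from the union $\Sigma$ of the edges and vertices.
Its geodesics project to billiard trajectories in $D$.

Every $x\in\hD$ has a neighbourhood isometric to a ball about the tip of the cone
$dr^2+r^2d\omega^2$ over a surface $Y_x$, the {\em link} of $x$. The link is a
topological sphere of curvature one with finitely many cone points, one for each edge
direction at $x$. The basic example is the {\em spindle}
\[
  S_a:\qquad d\varrho^2+\sin^2\!\varrho\,d\theta^2,\qquad
  0\le\varrho\le\pi,\quad\theta\in\R/a\mathbb{Z}.
\]
One has $Y_x=S_{2\pi}$ for $x\notin\Sigma$, and $Y_x=S_{2\alpha}$ inside an edge where
$D$ has the angle $\alpha\in(0,2\pi]$. Near each of its points, a link is isometric to a
neighbourhood of a pole of a spindle.

\begin{definition}\label{def_rays}
A {\em geometric arc} in a link is a path which is geodesic away from the cone points
and which, on reaching a cone point along the meridian $\theta$, leaves it along
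$\theta+\pi$ or $\theta-\pi$. Two points of a link are {\em opposite} if they are joined
by a geometric arc of length $\pi$. A {\em geometric ray} is a polygonal path in $\hD$
whose backward and forward directions are opposite at each of its points. The surface
$\G$ is {\em non-trapping} if for every $R$ there is $L_R<\infty$ such that no geometric
ray of length $L_R$ stays over $\bar B_R$.
\end{definition}

On $S_a$ the points opposite to $(\varrho,\theta)$ are $(\pi-\varrho,\theta\pm\pi)$.
Thus a geometric ray is a geodesic away from $\Sigma$, and it may run along an edge.
When it crosses an edge, it continues as the limit of the ordinary rays that pass the
edge on one side or the other. No condition is imposed on the remaining diffracted rays.

\begin{prop}\label{pr_star}
Suppose that $x\cdot\bn\ge0$ on every face of $D$, where the normal $\bn$ points into
$D$. Then $\G$ is non-trapping. This holds for all Lipschitz polyhedra that are
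star-shaped with respect to the origin, and for all screens whose faces lie in planes
through the origin.
\end{prop}

The second class contains all plane polygonal screens, with any number of holes and
components, as well as dihedral and trihedral reflectors. Our main result is the
following.

\begin{theorem}\label{thm_res}
Let $\G$ be non-trapping and $R>0$. There is $C>0$ such that, for all $k\ge1$ and all
$\bff\in\bL^2(D)$ supported in $\bar B_R$, the solution of \eqref{bvp} satisfies
\begin{equation}\label{res}
  \|\curl\bE\|_{0,D_R}+k\,\|\bE\|_{0,D_R}\le C\,\|\bff\|_{0,D}.
\end{equation}
\end{theorem}

The power of $k$ is optimal, as one sees by taking for $\bE$ the curl of a plane wave
that has been cut off to a ball away from $\G$.

The EFIE also sees the bounded components of $\R^3\setminus\bar\G$. Let $d(k)$ be the
distance from $k$ to their resonant wave numbers, with $d(k)=\infty$ if there is no such
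component. We set
\[
  M(k):=k\,\bigl(1+d(k)^{-1}\bigr).
\]

\begin{theorem}\label{thm_efie}
Let $\G$ be non-trapping, $k\ge1$ and $d(k)>0$. Then \eqref{efie} has a unique solution,
and
\[
  \|\bu\|_k\le C\,M(k)\sup_{0\ne\bv\in\bX}\frac{|\langle\bg,\bv\rangle|}{\|\bv\|_k}.
\]
\end{theorem}

\begin{theorem}\label{thm_bem}
Let $\G$ be non-trapping and $0<s<\frac12$. There are $k_0,c,C>0$, depending only on
$\G$, $s$ and the shape-regularity of the meshes, with the following property. If
$k\ge k_0$ and $M(k)\,(kh/p)^s\le c$, then \eqref{bem} is uniquely solvable for every
$\bg\in\bX'$, and
\[
  \|\bu-\bu_{hp}\|_k\le C\inf\{\|\bu-\bv\|_k;\ \bv\in\bX_{hp}\}.
\]
\end{theorem}

For a screen the condition reads $k^{3+\eps}h/p\le c(\eps)$, with arbitrary $\eps>0$,
and no wave number $k\ge k_0$ is excluded.

\section{Preliminaries}\label{sec_prelim}

\subsection{Geometric rays}

\begin{lemma}\label{lm_finite}
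Let $L>0$.
\begin{enumerate}
\item[{\rm(a)}] A point $\omega$ of a link has finitely many opposite points. Only
finitely many geodesics from $\omega$ reach a cone point after a length less than $\pi$.
\item[{\rm(b)}] There is a finite set $\CV\subset\Sigma$ containing all vertices, with
the following property. For $x\in\Sigma\setminus\CV$ and $|\zeta|<1$, only finitely many
unit speed geodesics of $\hD\setminus\Sigma$ leave $x$ with velocity component $\zeta$
along the edge and reach $\Sigma$ within length $L$.
\item[{\rm(c)}] Only finitely many geometric rays of length at most $L$ have both end
points, and no other point, in $\CV$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a cone point of a link, the polar angle along a geodesic is monotone and varies by
at most $\pi$. A geometric arc through the cone point is locally a limit of such
geodesics. Hence, within a small disc, the projection of a geometric arc to the unit
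sphere is straightened by a bounded number of reflections in the planes of the faces. By
compactness the same holds for every geometric arc of length at most $\pi$, and such an
arc meets a bounded number of cone points. If the arc starts at $\omega$ and has length
$\pi$, its straightened version ends at $-\omega$. If it is shorter and ends at a cone
point, its initial direction is determined by one of finitely many images of that point.
Since the projection is finite-to-one, (a) follows.

A non-radial geometric ray in a conical neighbourhood of $x$ projects to a geometric arc
in $Y_x$. The reflections that straighten this arc fix $x$ and turn the ray into a
segment, so the arc is shorter than $\pi$. Covering the boundary by finitely many such
neighbourhoods, we find a finite set $\mathcal G$ of isometries of $\R^3$ with the
following property. A geometric ray from $x$ to $x'$, of length at most $L$ and with no
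vertex in its interior, starts in the direction of $gx'-x\neq0$ for some
$g\in\mathcal G$. Moreover, it crosses a bounded number of edges. There are at most two
continuations at each crossing, so (c) holds for every finite set $\CV$ that contains
the vertices.

In (b), the initial direction lies on a circular cone with apex $x$ and points to one of
the finitely many segments $ge$, where $g\in\mathcal G$ and $e$ is an edge. A segment
meets at most two generators of the cone away from $x$, unless $\zeta=0$ and the segment
lies in the plane through $x$ normal to the edge. This happens for finitely many $x$,
and we add them to the vertices to form $\CV$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr_star}]
Let a geometric ray pass through $x$ with incoming and outgoing velocities $d_-,d_+$.
Let $\gamma:[0,\pi]\to\R^3$ be the projection of a geometric arc from $-d_-$ to $d_+$.
The vector $-\cos t\,\gamma(t)+\sin t\,\gamma'(t)$ equals $d_-$ at $t=0$ and $d_+$ at
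$t=\pi$, and it is constant along arcs of great circles. Each jump of $\gamma'$ results
from successive reflections, so it is a non-negative combination of the normals of the
faces at $x$. The same is then true of $d_+-d_-$, whence $x\cdot d_+\ge x\cdot d_-$.
Thus $(|x|^2)''\ge2$ along every geometric ray in the sense of distributions, and any
$L_R>2R$ will do.
\end{proof}

\subsection{Waves on a link}

Let $Y$ be a link or a spindle, and let $\Delta_Y$ be its Laplacian with form domain
$H^1(Y)$. We set
\[
  \lambda=(-\Delta_Y)^{1/2},\qquad \nu=(\lambda^2+\tfrac14)^{1/2},\qquad
  \CR=\nabla\lambda^{-1},
\]
where $\CR$ is zero on constants and an isometry on functions of mean zero. A sequence
{\em concentrates on} a closed set $Z\subset Y$ if it is bounded in $L^2(Y)$ and tends
to zero in $L^2$ outside every neighbourhood of $Z$. If $Z$ has measure zero, such a
sequence tends to zero weakly.

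\begin{lemma}\label{lm_local}
Let $g_n$ concentrate on a closed set $Z$ of measure zero.
\begin{enumerate}
\item[{\rm(a)}] The sequence $e^{-it\nu}g_n$ concentrates on $\{\dist(\cdot,Z)\le|t|\}$.
Up to $o(1)$, it depends only on the geometry of $Y$ near this set.
\item[{\rm(b)}] The sequence $\CR g_n$ concentrates on $Z$. The same holds for $\CR^*$
acting on vector fields.
\item[{\rm(c)}] If $F_n$ are uniformly bounded functions whose Lipschitz constants tend
to zero, then $F_n(\nu)g_n$ concentrates on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\cos(t\nu)$ has propagation speed one. So if $F$ is even and bounded and
$\supp\widehat F\subset[-b,b]$, then $F(\nu)$ enlarges supports by at most $b$ and
depends only on the geometry within that distance.

Extend the function $e^{-it\nu}$ from $\nu\ge\frac12$ to a smooth even function. Its
Fourier transform is smooth and rapidly decreasing away from $\pm t$. For each
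$\delta>0$ it is therefore a sum $F_1+F_2$, with $F_1$ as above for $b=|t|+\delta$ and
$F_2$ a Schwartz function. The operator $F_2(\nu)$ is compact, so $F_2(\nu)g_n\to0$.
This proves (a). For (b), split $(\nu^2-\frac14)^{-1/2}$, cut off below the second
eigenvalue of $\nu$, in the same way with $b=\delta$. Then $\nabla F_2(\nu)$ and its
adjoint are compact. For (c), convolve the even extension of $F_n$ with a fixed even
Schwartz function of integral one whose Fourier transform is supported in
$[-\delta,\delta]$. This changes $F_n$ by $o(1)$ uniformly.
\end{proof}

\begin{prop}\label{pr_link}
If $g_n$ concentrates on a finite set $Z\subset Y$, then $e^{\pm i\pi\nu}g_n$
concentrates on the set of points opposite to points of $Z$.
\end{prop}

\begin{proof}
By linearity and complex conjugation it suffices to treat $Z=\{\omega\}$ and
$g_n(t):=e^{-it\nu}g_n$. We may pass to subsequences.

{\bf Step 1: The spindle.} The eigenfunctions on $S_a$ are
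$e^{\pm i\sigma\theta}(\sin\varrho)^\sigma C_l^{(\sigma+1/2)}(\cos\varrho)$, where
$\sigma\in\frac{2\pi}a\mathbb N_0$, $l\in\mathbb N_0$, and the $C_l^{(\cdot)}$ are
Gegenbauer polynomials. They have $\nu=\sigma+l+\frac12$ and parity $(-1)^l$ under
$\varrho\mapsto\pi-\varrho$. Hence
\begin{equation}\label{antipode}
  (e^{-i\pi\nu}g)(\varrho,\theta)=-i\,(e^{-i\pi|D_\theta|}g)(\pi-\varrho,\theta),
  \qquad D_\theta=-i\partial_\theta .
\end{equation}
A sequence concentrating at one pole is thus mapped to one concentrating at the other.

Now let $g_n$ concentrate at $(\varrho_0,\theta_0)$ with $0<\varrho_0<\pi$. By the
Cauchy--Schwarz inequality, each of its Fourier modes in $\theta$ tends to zero. Let
$\Pi^+$ and $\Pi^-$ project onto the non-negative and the negative modes. On their
ranges $e^{-i\pi|D_\theta|}$ is the rotation by $\pi$ and by $-\pi$. The commutators of
$\Pi^\pm$ with smooth functions of $\theta$ are compact on $L^2(\R/a\mathbb Z)$, so they
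map bounded sequences with vanishing modes to null sequences. Therefore $g_n(\pi)$
concentrates on the points $(\pi-\varrho_0,\theta_0\pm\pi)$.

{\bf Step 2: Short times.} We use the microlocal defect measures \cite{Ger} of
$g_n(t)$, for fixed $t$, on the unit cotangent bundle of the regular part of $Y$. If a
sequence concentrates away from the cone points, its measure is transported by the
geodesic flow as long as the transported support stays away from them. This follows from
Lemma~\ref{lm_local}(a) and Egorov's theorem on the round sphere.

For small $t>0$ we may replace $Y$ by the spindle with pole $\omega$. There, by Step~1
and Lemma~\ref{lm_local}(a), $g_n(t)$ concentrates within distance $t$ of one pole and
within distance $\pi-t$ of the other, that is, on the circle $\varrho=t$. This holds for
all small $t$, so the measure is carried by the outgoing radial covectors.

{\bf Step 3: Passing a cone point.} Suppose that the measure of a solution $f_n(t)$ is
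carried by a single covector, whose geodesic reaches a cone point at time $t_0$ along
the meridian $\theta_0$. For small $\delta>0$, transplant $f_n(t_0-\delta)$ to the
corresponding spindle. At time $t_0$ the solution concentrates at the pole, by
Lemma~\ref{lm_local}(a). At time $t_0-\delta+\pi$ it concentrates on
$(\pi-\delta,\theta_0\pm\pi)$, by Step~1. So at time $t_0+\delta$ it concentrates within
distance $\delta$ of the pole and within distance $\pi-2\delta$ of these two points,
that is, on $(\delta,\theta_0\pm\pi)$. The same holds on $Y$, for all small $\delta$.
Thus $f_n$ splits into at most two sequences, each carried by a single covector that
moves along a geometric continuation.

{\bf Step 4: Conclusion.} By Lemma~\ref{lm_finite}(a), only finitely many of the radial
covectors in Step~2 meet a cone point before time $\pi$. Fix a small $t_1>0$. Using
smooth cut-offs whose supports shrink sufficiently slowly with $n$, we split $g_n(t_1)$
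into finitely many sequences, each carried by one of these covectors, and a remainder
whose measure gives them no mass. To the former we apply Step~3 finitely many times. Up
to an arbitrarily small error in $L^2$, the remainder is carried by a compact set of
covectors that meet no cone point before time $\pi$.

Consequently, for each $t<\pi$, the sequence $g_n(t)$ concentrates within distance
$\pi-t$ of the points opposite to $\omega$. We apply Lemma~\ref{lm_local}(a) and let
$t\to\pi$.
\end{proof}

\subsection{Auxiliary lemmas}

The first lemma follows by differentiation. Norms and inner products in it are those of
$L^2(Y)$, and primes denote derivatives in $r$.

\begin{lemma}\label{lm_radial}
Let $v(r)$ be a smooth function with values in the domain of $\lambda^2$ which solves
\begin{equation}\label{radial}
  -v''+r^{-2}\lambda^2v-k^2v=f .
\end{equation}
For a real Lipschitz function $\phi$ on $Y$, set
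\[
  Q_\phi=\|\phi v\|^2+\frac{\|\phi v'\|^2}{k^2}-\frac{\|\phi\nabla v\|^2}{k^2r^2},\qquad
  Q=Q_1,\qquad
  e=\|v\|^2+\frac{\|v'\|^2}{k^2}+\frac{\|\nabla v\|^2}{k^2r^2}.
\]
Then
\begin{align}
  Q_\phi'&=2k^{-2}\bigl[r^{-3}\|\phi\nabla v\|^2+r^{-2}\re(\nabla v,v'\nabla\phi^2)
           -\re(f,\phi^2v')\bigr],\label{Q1}\\
  (rQ)'&=e-2k^{-2}r\re(f,v'),\label{Q2}\\
  Q&=k^{-2}\bigl[2\|v'\|^2-\tfrac12(\|v\|^2)''-\re(f,v)\bigr].\label{Q3}
\end{align}
\end{lemma}

The next lemma relates the outgoing and the incoming part of a single mode.

\begin{lemma}\label{lm_bessel}
Let $\nu\ge0$ and $\kappa>0$ be numbers, and let $v$ solve
$-v''+(\nu^2-\frac14)r^{-2}v-\kappa^2v=f\in L^2$ with the Friedrichs condition at $r=0$.
For $\kappa r\ge\max\{1,2\nu\}$ define
\[
  q=\sqrt{\kappa^2-\nu^2/r^2},\qquad
  \Phi=rq-\nu\arccos\frac\nu{\kappa r}-\frac\pi4,\qquad
  w^\pm=\frac12\Bigl(v\mp\frac{i}{q}v'\Bigr),
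\]
and let $\psi(t)=(\pi\kappa t/2)^{1/2}J_\nu(\kappa t)$. Then $\int_0^r\psi^2\,dt\le Cr$
and, with absolute constants,
\begin{equation}\label{inout}
  w^+=e^{2i\Phi}w^-+\frac{i\,e^{i\Phi}}{\sqrt{\kappa q}}\int_0^r\psi f\,dt
      +O\Bigl(\frac{|w^+|+|w^-|}{\kappa r}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
The function $\psi$ solves the homogeneous equation and satisfies the Friedrichs
condition. Hence $v'\psi-v\psi'=-\int_0^r\psi f\,dt$. Debye's asymptotic formulas
\cite{Olver} give, uniformly for $\nu\le\kappa r/2$,
\[
  \psi=(\kappa/q)^{1/2}\bigl(\cos\Phi+O((\kappa r)^{-1})\bigr),\qquad
  \psi'=-(\kappa q)^{1/2}\bigl(\sin\Phi+O((\kappa r)^{-1})\bigr).
\]
Since $v'\cos\Phi+qv\sin\Phi=iq(w^+e^{-i\Phi}-w^-e^{i\Phi})$, we obtain \eqref{inout}.
The bound for $\psi$ follows from the same formulas and Lommel's identity
$2\int_0^XxJ_\nu^2\,dx=X^2J_\nu'(X)^2+(X^2-\nu^2)J_\nu(X)^2$.
\end{proof}

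Finally we recall a standard embedding. See \cite{Cos} for Lipschitz domains and
\cite{CD} for polyhedral domains, including those with screens.

\begin{lemma}\label{lm_Hs}
Let $0<s<\frac12$. Consider fields in $\bL^2(\R^3)$ with support in a fixed ball, whose
curl and divergence in $\R^3\setminus\bar\G$ are square integrable, and whose tangential
(or normal) trace vanishes on both sides of $\G$. This space, with the graph norm, is
continuously embedded in $\bH^s(\R^3)$.
\end{lemma}

\section{Defect measures and decompositions}\label{sec_dec}

In Sections~\ref{sec_dec}--\ref{sec_proof1} we assume that $\G$ is non-trapping and that
\eqref{res} fails for some $R$. We may suppose $\bar\G\subset B_R$. All objects then
depend on a sequence of wave numbers $k\to\infty$. We omit the index and pass to
subsequences freely.

Let $\CM(\bE,\bH)=(i\curl\bH,-i\curl\bE)$ be the self-adjoint Maxwell operator on
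$D_{3R}$, with the perfect conductor condition on the whole boundary. Its non-zero
spectrum is discrete by Lemma~\ref{lm_Hs}.

\begin{lemma}\label{lm_cluster}
There are finite sums $\bU=(\bE,\bH)=\sum_j\bU_j$ of mutually orthogonal eigenfunctions,
$\CM\bU_j=k_j\bU_j$, such that
\[
  \max_j|k_j-k|\to0,\qquad\|\bU\|_{0,D_{3R}}\to1,\qquad
  \|\bU\|_{0,D_{3R}\setminus B_{R'}}\to0\quad\hbox{for all }R'>R .
\]
\end{lemma}

\begin{proof}
There are solutions $\bE_0$ of \eqref{bvp} such that
$\bU_0=(\bE_0,(ik)^{-1}\curl\bE_0)$ satisfies $\|\bU_0\|_{0,D_{2R}}=1$, while
$\|\bff\|_{0,D}=o(k)$. By the energy flux identity, the far field of $\bU_0$ obeys
$\|\bU_\infty\|^2\le Ck^{-1}\|\bff\|_{0,D}\to0$.

For $r>R$, the Cartesian components of $v=r\bU_0$ solve \eqref{radial} on the unit
sphere with $f=0$. The norm $\|v(r)\|$ is non-increasing, because this is true of
$r|h_l^{(1)}(kr)|$ for every spherical Hankel function \cite[\S2.6]{Ned}. So $v$ is
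bounded in $L^2_{\rm loc}(R,\infty)$. By \eqref{Q1}, $Q$ increases to its limit
$2\|\bU_\infty\|^2$, and thus $Q\le o(1)$. Testing \eqref{Q3} with non-negative
functions, we see that $Q\to0$ in the sense of distributions. Then $e\to0$ by
\eqref{Q2}, so $\bU_0\to0$ in $\bL^2_{\rm loc}(\{r>R\})$.

Take $\chi\in C_0^\infty(B_{3R})$ with $\chi=1$ on $B_{2R}$. Then
$\delta:=\|(\CM-k)(\chi\bU_0)\|\to0$. Let $\bU$ be the spectral projection of
$\chi\bU_0$ onto the interval $[k-\sqrt\delta,k+\sqrt\delta]$. It differs from
$\chi\bU_0$ by at most $\sqrt\delta$.
\end{proof}

We extend $\bU$ to the double, with $\bE$ odd and $\bH$ even under the exchange of the
two copies. Away from $\Sigma$ the extension is smooth and divergence-free. In flat
coordinates it satisfies
\begin{equation}\label{quasi}
  \curl\bE-ik\bH=o(1),\quad\curl\bH+ik\bE=o(1),\quad(\Delta+k^2)\bU=o(k)
  \quad\hbox{in }\bL^2 .
\end{equation}
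Let $m$ be the weak limit of $|\bU|^2dx$ on $\hD$. It is a non-zero measure supported
over $\bar B_R$, and it may charge $\Sigma$.

Let $\mu$ be the trace of the semiclassical defect measure of $\bU$ at scale $1/k$ on
$T^*(\hD\setminus\Sigma)$. By \eqref{quasi} and the standard properties of these
measures \cite[Chapter~5]{Zw}, $\mu$ is carried by $\{|\xi|=1\}$, is invariant under the
geodesic flow in $\hD\setminus\Sigma$, and projects to the restriction of $m$ to
$\hD\setminus\Sigma$. Since $\G$ is non-trapping,
\begin{equation}\label{chords}
  \hbox{$\supp\mu$ is a union of geodesics of length less than $L_R$ with both ends on
  $\Sigma$.}
\end{equation}

We now decompose $\bU$ near an arbitrary point $x\in\hD$ over $\bar B_R$ by means of
Debye potentials. Let $\{r<r_0\}$ be a small conical neighbourhood of $x$, with link $Y$
and radial unit vector $\omega$. The subscripts $r$ and $T$ denote radial and transverse
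components.

\begin{lemma}\label{lm_debye}
Let $v=(v_1,v_2):=\bigl(\CR^*(r\,\omega\times\bH),\,\CR^*(r\,\omega\times\bE)\bigr)$.
Then $v$ solves \eqref{radial} with $f=o(k)$ in $L^2((0,r_0)\times Y)$, and each of its
modes satisfies the Friedrichs condition. Up to terms that are $o(1)$ in this space,
\begin{equation}\label{debye}
\begin{aligned}
  r\bE_T&=\tfrac ik\CR v_1'+(\CR v_2)\times\omega,&\qquad
  rE_r&=\tfrac{i}{kr}\lambda v_1,\\
  r\bH_T&=-\tfrac ik\CR v_2'+(\CR v_1)\times\omega,&\qquad
  rH_r&=-\tfrac{i}{kr}\lambda v_2 .
\end{aligned}
\end{equation}
Moreover, $m(\{x\})=0$.
\end{lemma}

\begin{proof}
Since $Y$ is a topological sphere, the Hodge decomposition shows that
\begin{equation}\label{hodge}
  (g_1,g_2)\mapsto\CR g_1+(\CR g_2)\times\omega
\end{equation}
is unitary from pairs of $L^2$-functions of mean zero onto the square integrable
tangential fields. Write $r\bE=e_0\omega+\CR e_1+(\CR e_2)\times\omega$ for the electric
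field of a single eigenfunction $\bU_j$, and likewise $r\bH$ with $h_0,h_1,h_2$. We test
Maxwell's equations with fields of the same form built from eigenfunctions of
$\Delta_Y$. This gives
\[
  ik_jh_0=\lambda e_2/r,\qquad ik_jh_1=e_2',\qquad ik_jh_2=\lambda e_0/r-e_1',
\]
and the same relations with $e$ and $h$ exchanged and $k_j$ replaced by $-k_j$. Hence
$v=(h_2,e_2)$ satisfies \eqref{radial} with $f=0$ and \eqref{debye} exactly, with $k_j$
in place of $k$. Each mode is a multiple of $r^{1/2}J_\nu(k_jr)$, since $\lambda v/r$ is
square integrable. Now sum over $j$. By orthogonality,
$\|\sum_jc_j\bU_j\|\le\max_j|c_j|\,\|\bU\|$ for any numbers $c_j$. So replacing $k_j$ by
$k$ produces the stated errors.

By \eqref{debye}, $e(r)-r^2\|\bU(r\,\cdot)\|^2_{0,Y}\to0$ in $L^1(0,r_0)$. Identities
\eqref{Q2} and \eqref{Q1} give, for fixed $0<t<r<r_0$,
\[
  \frac1t\int_0^te=Q(t)+o(1)\le Q(r)+o(1)=\frac1r\int_0^re+o(1).
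\]
Thus the ball of radius $t$ about $x$ has $m$-measure $O(t)$.
\end{proof}

\section{Propagation at edges and vertices}\label{sec_diff}

Let $\CV$ be the finite set of Lemma~\ref{lm_finite} for $L=L_R$. We first show that
outside $\CV$ the edges do not diffract the measure $\mu$.

\begin{prop}\label{pr_edge}
A geodesic in $\supp\mu$ that starts or ends at a point of $\Sigma\setminus\CV$ can be
continued through this point, as a geometric ray, by another geodesic in $\supp\mu$.
\end{prop}

\begin{proof}
We treat a geodesic that starts on the edge. The other case follows by exchanging $w^+$
and $w^-$ below. Use cylindrical coordinates $(r,\theta,z)$ about the edge, with
$\theta\in\R/a\mathbb Z$, and semiclassical dual variables $(\xi_r,\ell,\zeta)$. The
geodesic leaves $z=0$ at the angle $\theta_0$, with $\ell=0$ and $\zeta=\zeta_0$. Fix
$\zeta_1$ with $|\zeta_0|<\zeta_1<1$. Choose $r_1$ so small that the coordinates are
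valid on $\{r,|z|\le2r_1\}$ and this set contains no point of $\CV$. Let
$I=[r_0,2r_0]$, where $r_0$ is small in terms of $r_1$ and $\zeta_1$.

{\bf Step 1: Reduction to a scalar equation.} Maxwell eigenfunctions are smooth in $z$,
with values in $L^2$, near the interior of an edge; see \cite{CD}. The transverse
gradient of $u:=(E_z,H_z)$ is expressed by the equations through the fields and their
$z$-derivatives. Hence $u\in H^1$ locally, and $(\Delta+k^2)u=o(k)$ holds weakly across
the edge. In particular, $\nabla u=O(k)$ in $L^2_{\rm loc}$.

The matrix-valued defect measure of $\bU$ is polarised along $\bH=\xi\times\bE$,
$\xi\cdot\bE=0$. On this subspace $|u|^2=\frac12(1-\zeta^2)|\bU|^2$. So the measure of
$u$ is $\frac12(1-\zeta^2)\mu$.

Take $\chi\in C_0^\infty(-r_1,r_1)$ equal to one for $|z|\le r_1/2$. Take
$\beta\in C_0^\infty(\R^2)$ equal to one near $(0,\zeta_0)$ and supported in
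$\{|\zeta|<\zeta_1,\ 2|\ell|<r_0\sqrt{1-\zeta^2}\}$. Then
$v=\beta(D_\theta/k,D_z/k)(r^{1/2}\chi u)$ satisfies the equation of
Lemma~\ref{lm_bessel} with
\[
  \nu=|D_\theta|,\qquad\kappa=(k^2-D_z^2)^{1/2},\qquad
  f=\beta(D_\theta/k,D_z/k)(f_0+f_1).
\]
Here $f_0=o(k)$ in $L^2$. The commutator term $f_1$ is $O(k)$ and is supported in
$|z|\ge r_1/2$.

{\bf Step 2: The scattering relation.} We apply \eqref{inout} to each Fourier mode in
$(\theta,z)$, for $r\in I$. The contributions of $f_0$ and of the last term tend to zero
in $L^2$. For $f_1$ we use Schl\"afli's integral in the form
\[
  J_\nu(y)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(y\sin\sigma-\nu\sigma)}\,d\sigma
           +O\bigl((1+y)^{-1}\bigr),\qquad\hbox{uniformly in }\nu\ge0 .
\]
The remainder changes $\psi$ by $o(1)$ in $L^2(0,2r_0)$, so it contributes $o(1)$. The
main term acts on $f_1(t,\cdot)$ as a superposition of Fourier multipliers in $z$ with
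phases $\Phi+\kappa t\sin\sigma$. The derivatives of these phases with respect to $D_z$
are at most $C(\zeta_1)r_0$. By non-stationary phase, the kernels are $O(k^{-\infty})$
at distances greater than $r_1/4$, uniformly in the angular mode. Hence
\[
  w^+=e^{2i\Phi}w^-+o(1)\qquad\hbox{in }L^2(\{r\in I,\ |z|<r_1/4\}).
\]
The formula for $\Phi$ is smooth across $\nu=0$. Let $V_\pm$ be the multiplier
$e^{2i\Phi}$ with $\nu$ replaced by $\pm D_\theta$. With the projections $\Pi^\pm$ from
the proof of Proposition~\ref{pr_link}, we obtain in the same region
\begin{equation}\label{scatter}
  w^+=(\Pi^+V_++\Pi^-V_-)\,w^-+o(1).
\end{equation}

Regard $r$ as a parameter, and let $\mu^\pm$ be the defect measures of $w^\pm$ in the
variables $(r,\theta,z,\ell,\zeta)$. Since $k\xi_r=\pm q$ on $\supp\mu$, they are the
projections of $\frac12(1-\zeta^2)\chi^2\beta^2\mu$ restricted to $\pm\xi_r>0$. Points
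of $\supp\mu^-$ with $\ell=0$ lie on geodesics in $\supp\mu$ that end on the edge.

{\bf Step 3: Every fixed angular mode of $w^-$ tends to zero.} By \eqref{chords} and
Lemma~\ref{lm_finite}(b), for each $(r,z,\zeta)$ there are only finitely many $\theta$
with $(r,\theta,z,0,\zeta)\in\supp\mu^-$. Let $\eps>0$. Since $\supp\mu^-$ is compact,
there are $\delta>0$, finitely many real cut-offs $b_j(r,z,\zeta)$ with $\sum_jb_j^2=1$
on $\supp\mu^-$, and open sets $N_j\subset\R/a\mathbb Z$ of length less than $\eps$,
such that
\[
  \theta\in N_j\quad\hbox{on}\quad\supp\mu^-\cap\supp b_j\cap\{|\ell|\le\delta\}.
\]
Let $\chi_0\in C_0^\infty(-1,1)$ satisfy $0\le\chi_0\le\chi_0(0)=1$, and let $B_j$ be
the semiclassical quantisation of $b_j\chi_0(\ell/\delta)$. Then $B_jw^-\to0$ in
$L^2(\{\theta\notin N_j\})$. The projection $P$ onto a fixed Fourier mode in $\theta$
commutes with $B_j$. The Cauchy--Schwarz inequality in $\theta$ gives
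\[
  \limsup\|Pw^-\|^2=\limsup\sum_j\|PB_jw^-\|^2
  \le\frac\eps a\limsup\sum_j\|B_jw^-\|^2\le\frac\eps a\limsup\|w^-\|^2 .
\]
Thus $Pw^-\to0$.

{\bf Step 4: Conclusion.} By Egorov's theorem, the measure of $V_\pm w^-$ is the image
of $\mu^-$ under the translation of $(\theta,z)$ by minus the gradient of the phase. At
$\ell=0$ this translation is $\bigl(\pm\pi,\ 2r\zeta/\sqrt{1-\zeta^2}\bigr)$. It maps
the point at radius $r$ of an incoming geodesic to the point at radius $r$ of a
geometric continuation.

Suppose that neither geometric predecessor of our geodesic lies in $\supp\mu$. Then
$\Op(b)V_\pm w^-\to0$ for every symbol $b=b'(\theta)\,b''(r,z,\ell,\zeta)$ supported
close to the point of our geodesic with $r=\frac32r_0$. Since $\Op(b'')$ commutes with
$\Pi^\pm$, relation \eqref{scatter} gives
\[
  \Op(b)\,w^+=[b',\Pi^+]\,\Op(b'')(V_+-V_-)\,w^-+o(1).
\]
The commutator is compact on $L^2(\R/a\mathbb Z)$. It acts on a bounded sequence whose
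angular modes all tend to zero, by Step~3. Therefore $\Op(b)w^+\to0$, and our geodesic
is not in $\supp\mu$. This is a contradiction.
\end{proof}

The next result applies at any point, in particular at a vertex. It also controls the
part of $m$ on the edges, which $\mu$ does not see.

\begin{prop}\label{pr_vertex}
Suppose that, in a conical neighbourhood of $x\in\supp m$, the measure $m$ is carried by
the radial segments with directions in a finite set $Z\subset Y_x$. Then
$m=c_\omega\,dr$ on the segment with direction $\omega\in Z$, for a constant
$c_\omega\ge0$. If $c_\omega>0$, then $c_{\omega'}>0$ for some $\omega'\in Z$ opposite
to $\omega$.
\end{prop}

\begin{proof}
Let $v$ be as in Lemma~\ref{lm_debye}, and let $I$ be a compact interval in $(0,r_0)$.

{\bf Step 1: The angular frequency is $o(k)$.} Consider the Maxwell stress tensor
\[
  \mathbb T=\tfrac12|\bU|^2\,{\rm Id}-\re\bigl(\bE\otimes\bar\bE+\bH\otimes\bar\bH\bigr).
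\]
Away from $\Sigma$, its divergence is
$\re(\bar\bE\times\curl\bE+\bar\bH\times\curl\bH)$, which tends to zero in $L^1$ by
\eqref{quasi}. Use cylindrical coordinates $(\varrho,\theta,z)$ about one of the
segments, which may be an edge. Let $\chi\ge0$ be a cut-off supported near an interior
point of this segment.

We test $\dv\mathbb T$ with the field $\chi\varrho\,\partial_\varrho$. The axis
contributes nothing, since cutting off the set $\{\varrho<\delta\}$ costs at most
$C\int_{\varrho<2\delta}|\bU|^2$, which tends to zero with $\delta$ for fixed $k$. The
transverse trace of $\mathbb T$ is $|E_z|^2+|H_z|^2$. Hence
\[
  \limsup\int\chi\,(|E_z|^2+|H_z|^2)\le C\int\varrho\,|\nabla\chi|\,dm=0 .
\]
On the segment the direction $\partial_z$ is radial with respect to $x$. So
$E_r,H_r\to0$ in $L^2(\{r\in I\})$, and \eqref{debye} yields
\begin{equation}\label{angular}
  \lambda v=o(k)\quad\hbox{in }L^2(I\times Y_x).
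\end{equation}

Choose $N\to\infty$ with $N=o(k)$ and $\lambda v=o(N)$. Let $\chi_N=\chi_0(\nu/N)$,
where $\chi_0\in C_0^\infty(\R)$ equals one near zero. Then $y=(1-\chi_N)v\to0$ in
$L^2(I\times Y_x)$. The function $y$ solves \eqref{radial} with a right-hand side that
is $o(k)$. By \eqref{Q3}, $k^{-2}\|y'\|^2\le\|y\|^2+o(1)$ in the sense of distributions.
So $y'/k\to0$ in $L^2$ on every interior subinterval of $I$.

{\bf Step 2: The densities are constant.} Let $\phi=1$, or let $\phi$ be a cut-off that
equals one near $\omega\in Z$ and vanishes near the other points of $Z$. By \eqref{Q1}
and \eqref{angular}, $Q_\phi'\to0$ in $L^1(I)$. Along a subsequence,
$\|\phi v\|^2+k^{-2}\|\phi v'\|^2$ therefore converges to a constant in $L^1(I)$. In the
second case we call this constant $c_\omega$.

Passing to a further subsequence, we may assume that all the limits obtained so far hold
for almost every fixed $r\in I$, and that $\bU(r\,\cdot)$ concentrates on $Z$ for these
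$r$. By Lemma~\ref{lm_local}(b), the unitary map \eqref{hodge} and its inverse preserve
concentration at each point. So $(v(r),v'(r)/k)$ concentrates on $Z$, and it has the
same limiting mass at $\omega$ as $r\bU(r\,\cdot)$, namely $c_\omega$. The functions
$r^2\|\bU(r\,\cdot)\|^2$ converge in $L^1(I)$, hence are uniformly integrable. Therefore
$m=c_\omega\,dr$ on the segment.

{\bf Step 3: Conclusion.} Fix such an $r$ in the interior of $I$ and put
$g^\pm=\frac12(v(r)\mp iv'(r)/k)$. Both sequences concentrate on
$Z_+=\{\omega\in Z;\ c_\omega>0\}$, and $g^\pm-\chi_Ng^\pm\to0$ by Step~1. We apply
Lemma~\ref{lm_bessel}, with $\kappa=k$, to the modes of $\chi_Nv$. On these modes
$q/k\to1$ uniformly, and the integral term is $o(1)$ because $f=o(k)$. Thus
\[
  g^+=e^{-i\pi\nu}F(\nu)\,g^-+o(1),\qquad g^-=e^{i\pi\nu}\bar F(\nu)\,g^++o(1),\qquad
  F(\nu)=\chi_0(\nu/N)\,e^{i(2\Phi+\pi\nu)} .
\]
Since $\partial_\nu(2\Phi+\pi\nu)=2\arcsin(\nu/(kr))$, the Lipschitz constant of $F$ is
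$O(N/k+1/N)$ and tends to zero. By Lemma~\ref{lm_local}(c) and
Proposition~\ref{pr_link}, both $g^+$ and $g^-$ concentrate on the points opposite to
points of $Z_+$. Hence every point of $Z_+$ is one of them.
\end{proof}

\section{Proof of Theorem~\ref{thm_res}}\label{sec_proof1}

Suppose that \eqref{res} fails, and let $m$ and $\mu$ be the measures of
Section~\ref{sec_dec}.

{\bf Step 1: The energy lies on finitely many segments.} Take a geodesic in $\supp\mu$.
By \eqref{chords}, both its ends lie on $\Sigma$. As long as an end is not in $\CV$,
Proposition~\ref{pr_edge} continues it geometrically within $\supp\mu$. The resulting
ray stays over $\bar B_R$, so it is shorter than $L_R$. By the proof of
Lemma~\ref{lm_finite}, it crosses a bounded number of edges. The process therefore stops
in both directions at points of $\CV$. By Lemma~\ref{lm_finite}(c), $\supp\mu$ consists
of finitely many geodesics. Hence $m$ is carried by these geodesics and $\Sigma$, which
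is a finite union of segments.

{\bf Step 2: Conclusion.} The hypothesis of Proposition~\ref{pr_vertex} now holds at
every point of $\supp m$. The measure $m$ is non-zero, and it has no atoms by
Lemma~\ref{lm_debye}. So $\supp m$ is a finite graph with at least one segment. After
subdivision, the interior of each segment either avoids $\Sigma$ or lies inside an edge.
Each segment is then a geometric ray. By Proposition~\ref{pr_vertex}, it can be
continued geometrically at each end by a segment of the graph. Repeating this, we obtain
arbitrarily long geometric rays over $\bar B_R$. This contradicts the non-trapping
condition and proves the theorem. \hfill$\Box$

\section{Proofs of Theorems~\ref{thm_efie} and~\ref{thm_bem}}\label{sec_proof2}

\subsection{Scaling and the continuous problem}

Fix $R$ with $\bar\G\subset B_R$, and dilate space by the factor $k$. The wave number
becomes one, and $h/p$ becomes $\tau:=kh/p$. We keep the notation $\G$, $\bX$,
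$\bX_{hp}$ for the dilated objects.

We identify a surface current with the distribution that it defines in $\R^3$. By the
trace theorems for $\bH(\curl)$, see \cite{BC}, the space $\bX$ consists of the elements
of $\bH(\curl,\R^3)'$ supported in $\bar\G$. Write $\|\cdot\|_{\curl}$ for the norm of
$\bH(\curl,\R^3)$, and
\[
  \|\bv\|_*^2=\frac1{(2\pi)^3}\int_{\R^3}
  \frac{|\hat\bv|^2+|\xi\cdot\hat\bv|^2}{1+|\xi|^2}\,d\xi
\]
for the square of the dual norm. Let $\mathcal L=\curl\curl-1$, and let
$G=({\rm Id}+\nabla\dv)\Psi_1$ be its radiating inverse. Up to a common positive factor,
$\|\bv\|_k^2$ becomes $\|\bv\|_*^2$ and $a_k(\bu,\bv)$ becomes
$-\langle G\bu,\bv\rangle$. Let $\chi$ be the dilation of a fixed cut-off, with $\chi=1$
on $B_{2kR}$ and support in $B_{3kR}$.

Apply Theorem~\ref{thm_res} in the unbounded component and the spectral theorem in the
bounded ones. For every $\bff\in\bL^2(\R^3)$ supported in $B_{3kR}$, we obtain a
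radiating field $\bW$ with zero tangential trace on $\G$ such that
\begin{equation}\label{scaled}
  \bz:=\mathcal L\bW-\bff\in\bX,\qquad
  \|\bz\|_*+\|\bW\|_{\bH(\curl,B_{4kR})}\le C\,M(k)\,\|\bff\|_0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_efie}]
By the Riesz theorem, the datum is the tangential trace of
$\bV=(\curl\curl+1)^{-1}\by$ for some $\by\in\bX$, and its norm is
$\|\by\|_*=\|\bV\|_{\curl}$. The field
$\bff=\by-\mathcal L(\chi\bV)=2\chi\bV-[\mathcal L,\chi]\bV$ satisfies
$\|\bff\|_0\le C\|\by\|_*$, by interior regularity on $\supp\nabla\chi$. Take $\bW$ and
$\bz$ from \eqref{scaled}. Then $\chi\bV+\bW=G(\by+\bz)$, and this field has the
required trace. So $\bu=-(\by+\bz)$ solves the EFIE and satisfies the bound. If the
datum vanishes, then $G\bu=0$ in every component because $d(k)>0$. Hence $\bu=0$.
\end{proof}

\subsection{Decomposition and approximation}

The next three lemmas are $k$-uniform versions of known tools, cf.\ \cite{BC,BHH}.
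Throughout we assume $\tau\le1$. We write $\|\cdot\|_{1/2,\G}$ for the face-wise
$\bH^{1/2}$-norm.

Cover the undilated surface by finitely many charts in which it is the graph of a
piecewise linear function over a set $S$, where $S$ is a plane or a closed sector.
Dilate the charts and a subordinate partition of unity. The shear that flattens the
graph induces an isomorphism of $\bH(\curl,\R^3)$. Its dual acts on currents as the
Piola transform. It maps a current supported in the chart to a plane field $\bv$
supported in $S$. Integration over $\xi_3$ shows that $\|\cdot\|_*$ is equivalent to
$\|\bv\|_{\bH^{-1/2}(\R^2)}+\|\dv\bv\|_{H^{-1/2}(\R^2)}$, uniformly in $k$.

In each chart we fix $\eta\in C_0^\infty(\R^2)$ with integral one and small support in a
convex cone $\mathcal C$ satisfying $S+\mathcal C\subset S$. We write
$\eta_t=t^{-2}\eta(\cdot/t)$.

\begin{lemma}\label{lm_dec}
Every $\bv\in\bX$ can be written as $\bv=\bw+\curl_\G b$, with $\bw\in\bX$ and
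$\|\bw\|_{1/2,\G}\le C\|\bv\|_*$. If $\bv\in\bL^2(\G)$, then $b\in H_0^1(\G)$ and
$\|b\|_{1,\G}\le C\|\bv\|_{0,\G}$. Moreover,
$\|\curl_\G b\|_*^2\le C\|b\|_{0,\G}\|b\|_{1,\G}$ for all $b\in H^1_0(\G)$.
\end{lemma}

\begin{proof}
We work in a chart and use the homotopy formula of \cite{CMT}. The kernel
$\mathbf N=\int_0^1(x\eta)_t\,dt$ is supported in $\bar{\mathcal C}$. It satisfies
$\eta+\dv\mathbf N=\delta_0$ and $|\widehat{\mathbf N}(\xi)|\le C(1+|\xi|)^{-1}$. Hence
\[
  \bv=(\eta*\bv+\mathbf N*\dv\bv)+\curl\,(N_2*v_1-N_1*v_2).
\]
All terms are supported in $S$, and the bounds follow by the Fourier transform. The last
assertion is the interpolation inequality for $H^{1/2}(\R^2)$.
\end{proof}

We use three known approximation results. They keep their form under the dilation.
\begin{enumerate}
\item[(P1)] The element-wise $L^2$-projection $\Pi^0$ onto polynomials of degree $p-1$
satisfies $\|\phi-\Pi^0\phi\|_{0,K}\le C\tau^t|\phi|_{t,K}$ on each triangle $K$, for
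$t=\frac12,1$.
\item[(P2)] For $b\in H^1_0(\G)$ there is a piecewise polynomial $b_{hp}\in H_0^1(\G)$
of degree $p$ with $\|b-b_{hp}\|_{0,\G}+\tau|b-b_{hp}|_{1,\G}\le C\tau\|b\|_{1,\G}$; see
\cite{Mel}. The construction is local to vertex patches and applies on $\G$.
\item[(P3)] Let $\bw$ be as in Lemma~\ref{lm_dec}, with $\dv_\G\bw$ piecewise polynomial
of degree $p-1$. Its projection-based interpolant $\Pi\bw\in\bX_{hp}$ satisfies
$\dv_\G\Pi\bw=\dv_\G\bw$ and $\|\bw-\Pi\bw\|_{0,\G}\le C\tau^{1/2}\|\bw\|_{1/2,\G}$; see
\cite[Sections~5 and~6]{BHH}.
\end{enumerate}

\begin{lemma}\label{lm_approx}
Let $0<s<\frac12$. If $\bz\in\bX$ has the form $\bz=\curl\bF_1+\bF_2$ with
$\bF_1,\bF_2\in\bH^s(\R^3)$, then
$\inf_{\bv\in\bX_{hp}}\|\bz-\bv\|_*\le C\tau^s(\|\bF_1\|_s+\|\bF_2\|_s)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{jackson}
  \inf_{\bv\in\bX_{hp}}\|\by-\bv\|_*\le C\tau^{1/2}\|\by\|_{\bH(\dv_\G,\G)}
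  \qquad\forall\by\in\bX\cap\bH(\dv_\G,\G).
\end{equation}
On each triangle, solve the homogeneous Neumann problem
$\Delta\phi=({\rm Id}-\Pi^0)\dv_\G\by$, and set $\by_0=\nabla\phi\in\bX$. By (P1) with
$t=1$, we have $\|\by_0\|_{0,\G}\le C\tau\|\dv_\G\by\|_{0,\G}$. By (P1) with $t=\frac12$
and the trace theorem, $\|\dv\by_0\|_{H^{-1}(\R^3)}\le C\tau^{1/2}\|\dv_\G\by\|_{0,\G}$.
Now write $\by-\by_0=\bw+\curl_\G b$ and take $\bv=\Pi\bw+\curl_\G b_{hp}$. Then
\eqref{jackson} follows from Lemma~\ref{lm_dec}, (P2) and (P3).

Localisation and flattening preserve the form $\curl\bF_1+\bF_2$, because functions that
are constant on finitely many polyhedral cones are multipliers of $H^s$ for $s<\frac12$.
In a chart, $\bz$ and $\dv\bz$ thus lie in $H^{s-1}(\R^3)$, that is, in
$H^{s-1/2}(\R^2)$. Put $\by=\eta_\tau*\bz$ in each chart, and let
$A=\|\bF_1\|_s+\|\bF_2\|_s$. Then $\|\bz-\by\|_*\le C\tau^sA$ and
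$\|\by\|_{\bH(\dv_\G,\G)}\le C\tau^{s-1/2}A$. It remains to apply \eqref{jackson}.
\end{proof}

\begin{lemma}\label{lm_garding}
There is $\Lambda\ge2$, independent of $k$, $h$ and $p$, such that the Fourier
projection $\Theta$ onto $\{|\xi|\le\Lambda\}$ satisfies
\[
  \|\bv\|_*\le C\sup_{0\ne\by\in\bX_{hp}}
  \frac{|\langle({\rm Id}-\Theta)G\bv,\by\rangle|}{\|\by\|_*}+C\|\Theta\bv\|_*
  \qquad\forall\bv\in\bX_{hp}.
\]
\end{lemma}

\begin{proof}
Take $\bw$ from Lemma~\ref{lm_dec} and set $\by=\bv-2\Pi\bw$. By (P3),
$\dv_\G\by=-\dv_\G\bv$ and $\|\Pi\bw\|_{0,\G}+\|\by\|_*\le C\|\bv\|_*$. The symbol of
$G$ is $({\rm Id}-\xi\otimes\xi)/(|\xi|^2-1)$ for $|\xi|>1$. Hence
\[
  \re\langle({\rm Id}-\Theta)G\bv,\by\rangle
  =\frac1{(2\pi)^3}\int_{|\xi|>\Lambda}
  \frac{|\hat\bv|^2+|\xi\cdot\hat\bv|^2-2\re\hat\bv\cdot\overline{\widehat{\Pi\bw}}}
       {|\xi|^2-1}\,d\xi .
\]
The space $L^2(\G)$ is embedded in $H^{-3/4}(\R^3)$, uniformly in $k$. So the right-hand
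side is at least $(1-C\Lambda^{-1/4})\|\bv\|_*^2-\|\Theta\bv\|_*^2$. We choose $\Lambda$
large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm_bem}}

We use a duality argument of Schatz type, applied to the field generated by the error.
Let $\bu_{hp}$ be any solution of \eqref{bem}. Set $\bE=G(\bu-\bu_{hp})$ and
$\bV=\chi\bE$. Galerkin orthogonality says that $\langle\bV,\by\rangle=0$ for all
$\by\in\bX_{hp}$.

{\bf Step 1: Low frequencies.} Let $\bF\in\bL^2(\R^3)$ and $\bff=\chi\Theta\bF$, so that
$\|\bff\|_1\le C\|\bF\|_0$. Take $\bW$ and $\bz$ from the complex conjugate version of
\eqref{scaled}. Then $\bW=G^*(\bff+\bz)$ has zero tangential trace. Hence
$\langle\bE,\bff+\bz\rangle=\langle\bu-\bu_{hp},\bW\rangle=0$, and
\[
  \langle\Theta\bV,\bF\rangle=-\langle\bV,\bz-\by\rangle\qquad\forall\by\in\bX_{hp}.
\]
Off $\bar\G$ we have $\dv\bW=-\dv\bff$ and $\curl\curl\bW=\bW+\bff$. The field
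$\curl\bW$ is divergence-free and has zero normal trace.

For $k\ge k_0$, we cover $B_{3kR}$ by balls of fixed radii and bounded overlap, in which
$\G$ is congruent to one of finitely many configurations (a vertex, an edge, a face, or
the empty set). We apply Lemma~\ref{lm_Hs} in each ball and sum. This bounds the
$\bH^s(B_{3kR})$-norms of $\bW$ and $\curl\bW$ by $CM(k)\|\bF\|_0$. Since
\[
  \bz=\curl(\chi\curl\bW)-\nabla\chi\times\curl\bW-\chi(\bW+\bff),
\]
Lemma~\ref{lm_approx} yields
\begin{equation}\label{low}
  \|\Theta\bV\|_0\le C\,M(k)\,\tau^s\,\|\bV\|_{\curl}.
\end{equation}

{\bf Step 2: High frequencies.} Let $\by\in\bX_{hp}$ be arbitrary and put
$\bv=\by-\bu_{hp}$. Then
\[
  \mathcal L\bV=\bv+\mathbf r,\qquad \mathbf r=\bu-\by+[\mathcal L,\chi]\bE .
\]
As in the proof of Lemma~\ref{lm_cluster}, the integrals of $|\bE|^2$ and $|\curl\bE|^2$
over spheres of radius $r>kR$ are non-increasing in $r$. Since $\nabla\chi=O(k^{-1})$,
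it follows that
\[
  \|\mathbf r\|_*\le\|\bu-\by\|_*+Ck^{-1}\|\bV\|_{\curl}.
\]
We have
\[
  ({\rm Id}-\Theta)\bV=({\rm Id}-\Theta)G(\bv+\mathbf r),\qquad
  \Theta\bv=\mathcal L\Theta\bV-\Theta\mathbf r .
\]
The operator $({\rm Id}-\Theta)G$ is bounded from $\bH(\curl,\R^3)'$ to
$\bH(\curl,\R^3)$. Lemma~\ref{lm_garding} and Galerkin orthogonality therefore give
$\|\bv\|_*\le C(\|\Theta\bV\|_0+\|\mathbf r\|_*)$. The same bound follows for
$\|\bV\|_{\curl}$.

{\bf Step 3: Conclusion.} Together with \eqref{low}, this shows that
\[
  \|\bv\|_*+\|\bV\|_{\curl}\le C\|\bu-\by\|_*
  +C\bigl(M(k)\tau^s+k^{-1}\bigr)\|\bV\|_{\curl}.
\]
The last term is absorbed if $c$ is small and $k_0$ is large. Then
$\|\bu-\bu_{hp}\|_*\le C\|\bu-\by\|_*$. For $\bu=0$ this proves uniqueness, and hence
solvability, of the square system \eqref{bem}. \hfill$\Box$

\section{Concluding remarks}\label{sec_concl}

We have shown that diffraction at edges and vertices does not affect the high-frequency
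stability of scattering at a non-trapping polyhedral conductor. No restriction on the
angles or on the relative position of the edges and vertices is needed.

{\em Acoustic scattering.} The same proof gives
$\|\nabla u\|_{0,D_R}+k\|u\|_{0,D_R}\le C\|f\|_{0,D}$ for the Helmholtz equation with
the Dirichlet or the Neumann condition on a non-trapping $\G$. In Lemma~\ref{lm_cluster}
one uses eigenfunctions of the Laplacian, and $m$ is the limit of $|u|^2dx$. In
Lemma~\ref{lm_debye} one takes $v=ru$, and Proposition~\ref{pr_edge} is applied to $u$
itself. In Proposition~\ref{pr_vertex} the stress tensor is
$k^{-2}\re(\nabla u\otimes\nabla\bar u)+\frac12(|u|^2-k^{-2}|\nabla u|^2)\,{\rm Id}$.
Its second term tends to zero weakly, so \eqref{angular} follows as before.

{\em The non-trapping condition.} Ordinary rays that stay near the obstacle for an
arbitrarily long time carry waves which exclude a uniform estimate, cf.\ \cite{Ral}.
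Definition~\ref{def_rays} asks slightly more than their absence. A geometric ray that
touches several edges is a limit of ordinary rays near each of them, but not necessarily
along its whole length. We do not know whether a bound on ordinary rays alone implies
\eqref{res}.

{\em Sharpness for the integral equation.} The constant in Theorem~\ref{thm_res} is
obtained by contradiction and is not explicit in the geometry. The power of $k$ there is
optimal, but we do not claim this for Theorems~\ref{thm_efie} and~\ref{thm_bem}. Their
proofs bound the field within one wave length of $\G$ by the field in a whole ball. To
improve them, one would have to quantify how strongly waves can concentrate on faces and
edges.

\end{document}
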